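# Essential self-adjointness of the Ornstein–Uhlenbeck operator on Riemannian path and loop spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Ornstein–Uhlenbeck operator on the path space of any closed Riemannian manifold, damped or undamped, is essentially self-adjoint on smooth cylinder functions. The same holds for the undamped operator on pinned path spaces, including based loop spaces. Markov uniqueness and the equality of weak and strong Sobolev spaces follow. This answers questions of Elworthy and Li.

## 1. Introduction

Let $M$ be a compact connected smooth Riemannian manifold without boundary. Let $\mu$ be the law of Brownian motion $(\omega_t)_{0\le t\le1}$ started at $o\in M$. Write $\mathcal C$ for the space of cylinder functions $F=f(\omega_{s_1},\dots,\omega_{s_k})$ with $f$ smooth.

Fix a smooth endomorphism field $\kappa$ of $TM$. Using the Levi-Civita connection, define $W_{t,s}:T_{\omega_s}M\to T_{\omega_t}M$ by $\frac D{dt}W_{t,s}=-\kappa W_{t,s}$ and $W_{s,s}=I$. Put $W_t=W_{t,0}$ and
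$$D_sF=\sum_{s_j>s}W_{s_j,s}^*\nabla_jf,\qquad \mathcal E(F,F)=\mathbb E\int_0^1|D_sF|^2ds .$$
The Ornstein–Uhlenbeck operator $L:\mathcal C\to L^2(\mu)$ is defined by $\mathcal E(F,G)=-\langle LF,G\rangle$. The choice $\kappa=0$ gives the operator of Driver and Röckner [6]. The choice $\kappa=\frac12\mathrm{Ric}$ gives the damped gradient of Fang and Malliavin [12].

For pinned paths, take $\kappa=0$ and let $\nu$ be the law of the Brownian bridge from $o$ to $o'$. Replace $D_sF$ by $D_sF-W_s\int_0^1W_r^{-1}D_rF\,dr$. This defines $L^\circ:\mathcal C\to L^2(\nu)$.

**Previous results.** Elworthy and Li posed three problems [9, §1], [10, §1.3], discussed also in their 2006 ICM paper [11].

- Is $(L,\mathcal C)$ essentially self-adjoint?
- Is it at least *Markov unique*, meaning that only one self-adjoint extension generates a sub-Markovian semigroup?
- Is the form closure $\mathbb D^{2,1}$ of $\mathcal C$ equal to the weak Sobolev space $W^{2,1}$?

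The flat case is classical. Acosta [1] proved essential self-adjointness on a larger core for path groups. Aida proved it for paths and loops on Lie groups and for certain finite-codimensional submanifolds of Wiener space (see [9, §1]).

Building on Eberle [7], Elworthy and Li [9] showed that the last two problems are equivalent. They proved Markov uniqueness when there is an Itô map without redundant noise, as for invariant flat connections on groups. For general $M$ they showed that bounded functions with two bounded Fréchet derivatives lie in $\mathbb D^{2,1}$. For the Levi-Civita connection they wrote: "We do not know of any non-flat manifolds $M$ for which an answer is known to these questions" [11, §2.2]. I know of no later resolution.

**Theorem 1.** *Let $M$, $o$, $o'$ and $\kappa$ be arbitrary.*

*(a) $(L,\mathcal C)$ is essentially self-adjoint in $L^2(\mu)$.*

*(b) $(L^\circ,\mathcal C)$ is essentially self-adjoint in $L^2(\nu)$.*

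**Corollary 2 ($H=W$).** *Both operators are Markov unique. If $u\in L^2(\mu)$ satisfies $|\langle u,LG\rangle|\le C\,\mathcal E(G,G)^{1/2}$ for all $G\in\mathcal C$, then $u\in\mathbb D^{2,1}$, and likewise for $L^\circ$. In particular $W^{2,1}=\mathbb D^{2,1}$ on path space.*

**Method.** Wang, Yu, Zhang, Zhang and Zhao [17] prove $H=W$ on open subsets of Gaussian $\ell^2$ by combining two devices. They reduce the dimension by conditional expectation, and they truncate by a function $\chi(Q)$ of one additive functional whose derivatives have dimension-free bounds. We use the same pair.

On a curved path space, $L$ does not commute with conditioning on $\omega_{1/n},\dots,\omega_1$. The new step is Proposition 7: after truncation, the resulting error is bounded independently of $n$. Finite-dimensional approximation has a long history in uniqueness problems [7, 16], and our discrete metric is modelled on that of Andersson and Driver [2].

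Sections 2–6 prove (a), and Section 7 proves (b). Constants $c,C$ never depend on $n$ or on the indices.

## 2. A formula for $L$

Fix an isometric embedding $\iota:M\to\mathbb R^m$, with second fundamental form $\mathrm{II}$. Let $P_x$ be the orthogonal projection onto $T_xM$, with columns $e_1(x),\dots,e_m(x)$. Maps defined on $T_xM$ are extended to $\mathbb R^m$ by composing with $P_x$.

Let $db_s=d\omega_s-\frac12\Delta\iota(\omega_s)ds$ be the Itô differential of the path. We write $O_*(\epsilon)$ for a random quantity whose $L^p$ norm is at most $C_p\epsilon$ for every $p<\infty$. For adapted $Y$ and an interval $I$, the Burkholder inequality gives
$$\Big\|\int_IY\,db\Big\|_p\le C_p|I|^{1/2}\sup_{s\in I}\|Y_s\|_{2p}.\tag{1}$$
Call $Y$ *tame* if it is bounded and $dY=Y'db+Y''ds$ with $Y',Y''$ bounded and adapted. For tame $Y$, two applications of (1) give
$$\int_s^tY\,db=Y_s(\omega_t-\omega_s)+O_*(t-s).\tag{2}$$
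Since $dW=\mathrm{II}(\circ d\omega,W)-\kappa W\,dt$, it follows that
$$W_{t,s}=P_{\omega_s}+\mathrm{II}_{\omega_s}(\omega_t-\omega_s,\cdot)+O_*(t-s).\tag{3}$$
Pathwise, $W_{t,s}$ and its inverse are bounded, and $W_{t,s}$ is within $C(t-s)$ of stochastic parallel transport.

We use the Bismut–Driver integration by parts formula [3, 4, 5, 12]. Let $v$ be an adapted vector field along $\omega$ with $v_0=0$ and $Dv/ds$ bounded. Let $\Psi$ be a smooth function of finitely many pairs $(\omega_t,W_t)$. Then
$$\mathbb E[d\Psi(v)]=\mathbb E[\Psi\,\delta(v)],\qquad \delta(v)=\int_0^1\Big\langle\frac{Dv}{ds}+\tfrac12\mathrm{Ric}\,v,\ db\Big\rangle.\tag{4}$$
Here $d\Psi(v)$ is computed by the chain rule from $d\omega_t(v)=v_t$ and
$$\nabla_vW_t=W_t\int_0^tW_s^{-1}\big(R(\circ d\omega_s,v_s)-\nabla_{v_s}\kappa\,ds\big)W_s .$$

Put
$$N_t=\int_0^t(W_s^*W_s)^{-1}ds,\qquad \Gamma(t,s)=W_tN_{t\wedge s}W_s^*,\qquad V_t=\Gamma(t,t).$$
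For an orthonormal basis $(\varepsilon_a)$ of $T_oM$, let $v^{t,a}_s=W_sN_{s\wedge t}\varepsilon_a$. Then
$$\int_0^1\langle D_sF,D_sG\rangle ds=\sum_{j,a}\langle\nabla_jf,W_{s_j}\varepsilon_a\rangle\,dG(v^{s_j,a}).$$
Applying (4) to each term gives (compare [14])
$$LF=\sum_{j,l}\langle\nabla_j\nabla_lf,\Gamma(s_j,s_l)\rangle+\sum_j\langle\nabla_jf,Z_{s_j}\rangle,\tag{5}$$
where
$$Z_t=\sum_a\big[(\nabla_{v^{t,a}}W_t)\varepsilon_a-\delta(v^{t,a})W_t\varepsilon_a\big].$$

Set $c_t=\int_0^tW_s^*(\frac12\mathrm{Ric}-\kappa)^*db_s$. Then
$$\sum_a\delta(v^{t,a})\varepsilon_a=\int_0^tW_s^{-1}db_s+\int_0^t\dot N_s(c_1-c_s)\,ds .$$
Consequently
$$Z_t=W_t\Big(\int_0^tW_s^{-1}\sigma_s(\omega_s,V_s)\,db_s+\int_0^t\zeta_s\,ds\Big),\tag{6}$$
with
$$\sigma_s(x,V)\xi=\sum_aR(\xi,Ve_a)e_a-\xi,\qquad \zeta_s=W_s^{-1}\tau(\omega_s,V_s)-\dot N_s(c_1-c_s).$$
The smooth map $\tau$ collects the Itô correction and the term in $\nabla\kappa$. About $\sigma$ we will use only that it is smooth in $(s,x)$ and affine in $V$.

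## 3. Short Brownian bridges

Fix $d_0>0$ below the injectivity radius. For $d=d(x,y)\le d_0$, let $\Pi=\Pi(y,x)$ be parallel transport from $x$ to $y$ along the minimal geodesic. Say that a two-point tensor $a(t,x,y)$ has *order* $r\ge1$ if, for small $t$ and $d\le d_0$,
$$|a|\le C(\sqrt t+d)^r,\qquad|\nabla a|\le C(\sqrt t+d)^{r-1}.$$
Here $\nabla$ acts in both $x$ and $y$. Let $p_t$ be the heat kernel of $\frac12\Delta$, and let $\mathbb E^t_{x,y}$ be expectation for the bridge of duration $t$.

**Lemma 3.** *For $t>0$, the expectations $\mathbb E^t_{x,y}W_t^{\otimes j}$ and $\mathbb E^t_{x,y}V_t$ are smooth on $M\times M$. With $\eta=W_t-\Pi$:*

1. *$\mathbb E^t_{x,y}\eta$ has order $2$.*
2. *$\mathbb E^t_{x,y}(\eta\otimes\eta)$ and $\mathbb E^t_{x,y}V_t-tI$ have order $4$.*
3. *$\mathbb E^t_{x,y}|\eta|^p$ has order $2p$ for every even $p\ge2$, where $|\cdot|$ is the Hilbert–Schmidt norm.*
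4. *$|\nabla(\log p_t+d^2/2t)|\le C(t+d)$ for small $t$ and $d\le d_0$.*

*Proof.* Let $\mathcal K$ be a smooth endomorphism field of a tensor bundle, and let $\frac D{dt}\mathcal W=-\mathcal K\mathcal W$ with $\mathcal W_0=I$. By the Feynman–Kac formula, $p_t(x,y)\mathbb E^t_{x,y}\mathcal W_t^*$ is the heat kernel of $\frac12\Delta-\mathcal K^*$. This covers $W_t^{\otimes j}$. It also covers $V_t$, by taking $\mathcal K(V,u)=(\kappa V+V\kappa^*-uI,0)$ on $\mathrm{End}(TM)\oplus\mathbb R$. Smoothness follows.

We now use the strong heat kernel expansion [15, Theorem 1.1], which holds for every Laplace-type operator on $M$, self-adjoint or not. It states that the heat kernel, divided by $(2\pi t)^{-\dim M/2}e^{-d^2/2t}$, has an expansion $\sum_jt^ja_j(x,y)$ on $\{d\le d_0\}$. The coefficients are smooth, and the remainder after the term $t^J$ is $O(t^{J+1})$ in every $C^k$ norm.

For $p_t$ the leading coefficient is positive and equals $1+O(d^2)$, which gives statement 4. Taking quotients shows that each tensor $a$ in statements 1–3 has an expansion of the same kind.

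Taylor's formula gives $\Pi(y,x)=P_x+\mathrm{II}_x(y-x,\cdot)+O(d^2)$. By (3), $\eta\,1_{d(x,\omega_t)\le d_0}=O_*(t)$ for unconditioned Brownian motion started at any $x$. Also $|V_t-tI|\le Ct^2$ pathwise. Since $p_t(x,y)\ge ct^{-\dim M/2}$ for $d\le\sqrt t$, each of our tensors satisfies
$$\int_{|z|\le1}|a(t,x,\exp_x\sqrt t z)|\,dz\le Ct^{r/2},\tag{7}$$
where $r$ is its claimed order.

Trivialize by radial parallel transport and Taylor expand the $a_j$. For $|z|\le1$ this gives
$$a(t,x,\exp_x\sqrt tz)=\sum_{i<r}t^{i/2}q_i(x,z)+O(t^{r/2}),$$
where $q_i$ is the sum over $j$ of the Taylor terms of degree $i-2j$ of $a_j$. By (7), $q_0,\dots,q_{r-1}$ vanish successively. So $a_j$ vanishes to order $r-2j$ along the diagonal whenever $2j<r$. The expansion in $C^1$ now shows that $a$ has order $r$. ∎

## 4. Dimension reduction and truncation

### Conditioning

Put $t_k=k/n$, $I_k=[t_{k-1},t_k]$ and $x_k=\omega_{t_k}$. The point $x=(x_1,\dots,x_n)\in M^n$ has law $\mu_n$, with density $\varrho=\prod_kp_{1/n}(x_{k-1},x_k)$. We identify $f\in C^\infty(M^n)$ with $f(x)\in\mathcal C$. On $M^n$, $\nabla$ denotes the product connection. Let $\mathbb E_n$ be conditional expectation given $x$.

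Given $x$, the pieces $\omega|_{I_k}$ are independent bridges. Let $\omega'$ be a conditionally independent copy of $\omega$. Let $\omega^{(i)}$ be $\omega$ with its $i$-th piece replaced by that of $\omega'$. It has law $\mu$, and a superscript $(i)$ means evaluation on $\omega^{(i)}$. The Efron–Stein inequality [8], applied conditionally, reads
$$\|\Phi-\mathbb E_n\Phi\|_2^2\le\tfrac12\sum_i\mathbb E|\Phi-\Phi^{(i)}|^2.\tag{8}$$

Set
$$U_k=W_{t_k,t_{k-1}},\qquad\Sigma_k=\int_{I_k}W_{t_k,s}W_{t_k,s}^*ds,\qquad\mathsf V_k=V_{t_k}.$$
The pair $(U_k,\Sigma_k)$ depends only on the $k$-th piece. We have
$$\mathsf V_k=U_k\mathsf V_{k-1}U_k^*+\Sigma_k,\qquad\Gamma(t_k,t_l)=U_k\cdots U_{l+1}\mathsf V_l\quad(k\ge l).\tag{9}$$
Thus, for a fixed path, $\Gamma=(\Gamma(t_k,t_l))$ is the covariance of the chain
$$v_0=0,\qquad v_k=U_kv_{k-1}+\xi_k,\tag{10}$$
where the $\xi_k$ are independent centred Gaussian vectors with covariances $\Sigma_k$. In particular $\Gamma$ is positive definite.

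By (9), independence and Lemma 3, $\mathbb E_n\Gamma$ is smooth on $M^n$. Write $\mathsf a(f,g)=(\mathbb E_n\Gamma)(df,dg)$, so that $\mathcal E(f,g)=\int\mathsf a(f,g)\,d\mu_n$. It follows that
$$L_nf:=\mathbb E_nLf=\varrho^{-1}\mathrm{div}\big(\varrho\,(\mathbb E_n\Gamma)\nabla f\big)$$
is an elliptic operator with smooth coefficients on the compact manifold $M^n$.

### The truncation

Define
$$w_k=\big(1+n\,d(x_{k-1},x_k)^2\big)^{1/2},\qquad Q=\frac1n\sum_{k=1}^nw_k^6 .$$
All moments of $w_k$, conditional on the path up to time $t_{k-1}$, are bounded uniformly. So $Q$ is at most a constant plus an average of $n$ martingale differences with bounded variances. We can therefore fix $K$ with
$$\sup_{k,n}\|w_k\|_p<\infty\quad(p<\infty),\qquad\mu(Q>K)\to0.\tag{11}$$

Let $\mathcal U=\{Q<3K\}\subset M^n$. On $\mathcal U$ we have $w_k\le(3Kn)^{1/6}$. We take $n$ so large that $d(x_{k-1},x_k)<d_0$ and $w_k^2\le n$ there. We will often use that $\frac1n\sum_kw_k^j\le3K$ on $\mathcal U$ for $j\le6$.

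Put $\Pi_k=\Pi(x_k,x_{k-1})$ and $\eta_k=U_k-\Pi_k$, with $\eta_k=0$ if $d(x_{k-1},x_k)>d_0$. Let
$$\lambda_k=1+n|\eta_k(\omega)|+n|\eta_k(\omega')|,\qquad\Lambda=\frac1n\sum_k\lambda_k^2 .$$
Lemma 3 and Minkowski's inequality give, on $\mathcal U$,
$$\mathbb E_n\lambda_k^p\le C_pw_k^{2p},\qquad\mathbb E_n\Lambda^p\le C_p.\tag{12}$$

### A frame on $\mathcal U$

For a tangent vector $v=(v_1,\dots,v_n)$, with $v_0=0$, set
$$\partial_kv=\sqrt n\,(v_k-\Pi_kv_{k-1}),\qquad\|v\|^2=\sum_k|\partial_kv|^2 .$$
Note that $|v_k|\le\|v\|$. Let $\Pi_{k,i}$ be parallel transport from $x_i$ to $x_k$ along the geodesic polygon. For $\alpha=(i,a)$ with $i\le n$ and $a\le m$, put $w_\alpha=w_i$ and define
$$(X_\alpha)_k=n^{-1/2}1_{k\ge i}\,\Pi_{k,i}e_a(x_i).$$
Then $\partial_kX_\alpha=\delta_{ki}e_a(x_i)$. So the $X_\alpha$ form a Parseval frame for $\|\cdot\|$:
$$v=\sum_{i,a}\langle\partial_iv,e_a(x_i)\rangle X_{i,a}.\tag{13}$$
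Write $\mathsf Df=(X_\alpha f)_\alpha$, so that $|\mathsf Df|=\sup_{\|v\|\le1}df(v)$. Put $\ell_\alpha=-\varrho^{-1}\mathrm{div}(\varrho X_\alpha)$.

Every component of $X_\alpha$ has length at most $n^{-1/2}$. Hence a tensor $a$ of order $r$, evaluated at $(1/n,x_{k-1},x_k)$, satisfies
$$|a|+|\nabla_{X_\alpha}a|\le C(w_k/\sqrt n)^r.\tag{14}$$
Since $\nabla\Pi$ vanishes on the diagonal, we also have
$$|\nabla\Pi_k|\le Cw_k/\sqrt n,\qquad|\nabla_{X_\alpha}\Pi_k|\le Cw_k/n,\qquad|\nabla_{X_\alpha}\Pi_{k,i}|\le C.\tag{15}$$

**Lemma 4.** *On $\mathcal U$, for all $\alpha$ and $\beta=(l,b)$:*

1. *$\|\nabla_{X_\alpha}X_\beta\|\le Cn^{-1/2}$.*
2. *$|\mathsf Dw_k|\le1$ and $|X_\beta w_k^2|+|X_\alpha X_\beta w_k^2|\le C(\delta_{kl}+1/n)w_k$.*
3. *$|\ell_\alpha|\le Cw_\alpha$.*

*Proof.* Differentiating the definition of $\partial_k$ gives
$$\partial_k\nabla_{X_\alpha}X_\beta=\nabla_{X_\alpha}(\partial_kX_\beta)+\sqrt n\,(\nabla_{X_\alpha}\Pi_k)(X_\beta)_{k-1}.$$
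This has length at most $C(\delta_{kl}n^{-1/2}+w_k/n)$. Squaring and summing over $k$ proves statement 1.

Let $z_k=-\sqrt n\exp_{x_k}^{-1}x_{k-1}$. The first variation formula says $d(w_k^2/2)(v)=\langle z_k,\partial_kv\rangle$. Since $|z_k|\le w_k$ and $|\nabla_{X_\alpha}z_k|\le C$, statement 2 follows.

By statement 2 and Lemma 3(4),
$$|X_\alpha\log\varrho|\le Cw_\alpha+\frac Cn\sum_kw_k\le Cw_\alpha .$$
For $k\ne i$, the vector $\Pi_{k,i}e_a(x_i)$ depends on $x_k$ only through its last transport factor. By (15), the $k$-th component of $X_{i,a}$ therefore contributes at most $Cw_k/n$ to $\mathrm{div}X_{i,a}$. The $i$-th contributes at most $Cn^{-1/2}$. This proves statement 3. ∎

### The second-order coefficients

Let $G_{kl}$ be the covariance of $\partial_kv$ and $\partial_lv$ for the chain (10). For $\alpha=(k,a)$ and $\beta=(l,b)$ put
$$G_{\alpha\beta}=\langle e_a(x_k),G_{kl}e_b(x_l)\rangle,\qquad A_{\alpha\beta}=\mathbb E_nG_{\alpha\beta}.$$
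By (13), $\Gamma=\sum G_{\alpha\beta}X_\alpha\otimes X_\beta$ on $\mathcal U$. Hence
$$\mathsf a(f,g)=\sum A_{\alpha\beta}X_\alpha f\,X_\beta g,\qquad L_nf=\sum(X_\alpha-\ell_\alpha)(A_{\alpha\beta}X_\beta f).\tag{16}$$

**Lemma 5.** *On $\mathcal U$:*

1. *$|\mathsf V_k-\mathsf V_k^{(i)}|\le C\lambda_i/n$ and $|G_{kl}-G_{kl}^{(i)}|\le C\frac{\lambda_k\lambda_l}n\big(\delta_{ki}+\delta_{li}+\frac{\lambda_i}n\big)$.*
2. *$|A_{\alpha\beta}|+|X_\gamma A_{\alpha\beta}|\le C(\delta_{kl}+w_k^2w_l^2/n)$ for every $\gamma$. In particular the matrices $A$ and $X_\gamma A$ have operator norm at most $C$.*
3. *$\mathsf a(f,f)\ge c|\mathsf Df|^2$.*

*Proof.* For the chain (10), $\partial_kv=\sqrt n(\eta_kv_{k-1}+\xi_k)$. Therefore
$$\begin{aligned}G_{kk}&=n(\Sigma_k+\eta_k\mathsf V_{k-1}\eta_k^*),\\ G_{kl}&=n\,\eta_kU_{k-1}\cdots U_{l+1}(\Sigma_l+U_l\mathsf V_{l-1}\eta_l^*)\qquad(k>l).\end{aligned}\tag{17}$$

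*Statement 1.* Since $|n\Sigma_k-I|\le C/n$, formula (17) gives $|G_{kl}-\delta_{kl}I|\le C\lambda_k\lambda_l/n$, on both $\omega$ and $\omega^{(i)}$. This settles the case $i\in\{k,l\}$.

Resampling piece $i$ changes $U_i$ and $\Sigma_i$ by at most $C\lambda_i/n$. The same is then true of each product of consecutive $U_j$ and, by (9), of each $\mathsf V_j$. If $i\notin\{k,l\}$, the factors $\eta_k,\eta_l,\Sigma_l$ in (17) do not change, and the bound follows.

*Statement 2.* In this paragraph, "derivative" means $\nabla_{X_\gamma}$. By Lemma 3 and (14):

- $\mathbb E_n\eta_k$ and its derivative are at most $Cw_k^2/n$.
- $\mathbb E_n(\eta_k\otimes\eta_k)$, $\mathbb E_n\Sigma_k-I/n$ and their derivatives are at most $Cw_k^4/n^2\le Cw_k^2/n$.

With (15), the derivatives of $\mathbb E_nU_k$ and $\mathbb E_n(U_k\otimes U_k)$ are at most $Cw_k^2/n$. Consecutive products of these maps are bounded, being conditional expectations of $W$ or $W\otimes W$. By the Leibniz rule, their derivatives are at most $\frac Cn\sum_jw_j^2\le C$. By (9), $\bar{\mathsf V}_k=\mathbb E_n\mathsf V_k$ and its derivative are bounded too.

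For $k>l$, independence gives
$$\mathbb E_nG_{kl}=n\,(\mathbb E_n\eta_k)(\mathbb E_nU_{k-1})\cdots(\mathbb E_nU_{l+1})\;\mathbb E_n\big[\Sigma_l+(\Pi_l+\eta_l)\bar{\mathsf V}_{l-1}\eta_l^*\big].$$
The last factor and its derivative are at most $Cw_l^2/n$. Similarly, $\mathbb E_nG_{kk}-I$ and its derivative are at most $Cw_k^4/n$. This proves the entrywise bound. The operator bound follows from $\frac1n\sum w_k^4\le C$.

*Statement 3.* Let $y_k=\sum_{j\ge k}W_{t_j,t_k}^*\nabla_jf$. For every tangent vector $v$,
$$df(v)=\sum_k\langle y_k,v_k-U_kv_{k-1}\rangle,\qquad\Gamma(df,df)=\sum_k\langle y_k,\Sigma_ky_k\rangle\ge\frac cn\sum_k|y_k|^2.\tag{18}$$
Also
$$n\sum_k|v_k-U_kv_{k-1}|^2\le2\|v\|^2\Big(1+n\sum_k|\eta_k|^2\Big)\le4\Lambda\|v\|^2 .$$
So $|\mathsf Df|\le C\Lambda^{1/2}\Gamma(df,df)^{1/2}$. Apply $\mathbb E_n$, Cauchy–Schwarz and (12). ∎

### The first-order coefficients

**Lemma 6.** *There are path functionals $r_k$ such that, when $x\in\mathcal U$,*
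$$Z_{t_k}-\Pi_kZ_{t_{k-1}}=\sigma_{t_{k-1}}(x_{k-1},\mathsf V_{k-1})(x_k-x_{k-1})+r_k .$$
*They satisfy $r_k=O_*(n^{-1})$, and $r_k-r_k^{(i)}=O_*(n^{-2})$ for $i\ne k$.*

*Proof.* Call a process $Y$, not necessarily adapted, *stable* if $Y_s=O_*(1)$ for all $s$ and
$$Y_s-Y_s^{(i)}=O_*(1/n)\qquad\text{for }s\notin(t_{i-1},t_i),$$
uniformly in $s,i,n$. Stability is preserved by sums, products, indefinite Lebesgue integrals and evaluation at time $1$. Smooth functions of $(s,\omega_s)$ are stable.

By (3), $U_i-U_i^{(i)}=O_*(1/n)$, because the two pieces have the same endpoints. Hence $W$, $W^{-1}$, $N$ and $V$ are stable.

If $Y$ is tame and stable, then $\int_0^\cdot Y\,db$ is stable. To see this, compare the integrals on $\omega$ and $\omega^{(i)}$.

- Before $t_{i-1}$ they agree.
- On $I_i$ both equal $Y_{t_{i-1}}(x_i-x_{i-1})+O_*(1/n)$, by (2).
- After $t_i$ the integrators agree, and we apply (1) to $Y-Y^{(i)}$. By the Markov property, (1) remains valid there when the filtration is enlarged by $\omega'|_{I_i}$.

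It follows that $c$, $\zeta$ and $Z$ are stable.

For $s\in I_k$, the tensor $V_s$ is an affine function of $\mathsf V_{k-1}$ whose coefficients depend only on the $k$-th piece. So (6) gives
$$Z_{t_k}-U_kZ_{t_{k-1}}=J_k(\mathsf V_{k-1})+W_{t_k}\int_{I_k}\zeta_s\,ds,$$
where
$$J_k(\mathsf V_{k-1})=U_k\int_{I_k}W_{s,t_{k-1}}^{-1}\sigma_s(\omega_s,V_s)\,db_s$$
and the affine map $J_k$ depends only on the $k$-th piece. Let $J_k^0(V)=\sigma_{t_{k-1}}(x_{k-1},V)(x_k-x_{k-1})$. By (2) and (3), the coefficients of $J_k-J_k^0$ are $O_*(1/n)$. Set
$$r_k=(J_k-J_k^0)(\mathsf V_{k-1})+\eta_kZ_{t_{k-1}}+W_{t_k}\int_{I_k}\zeta_s\,ds .$$
Both $J_k-J_k^0$ and $\eta_k$ are $O_*(1/n)$, and neither changes when a piece $i\ne k$ is resampled. The two estimates follow from stability and Hölder's inequality. ∎

## 5. An estimate independent of the dimension

**Proposition 7.** *For all large $n$ and all $f\in C_c^\infty(\mathcal U)$,*
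$$\|Lf\|_2\le C\,\mathcal N(f),\qquad\text{where }\ \mathcal N(f)=\|f\|_\infty+\|\mathsf Df\|_2+\|L_nf\|_2 .$$

*Proof.* Write $\mathcal N=\mathcal N(f)$. Integrals are taken against $\mu_n$.

**Step 1: second derivatives.** Fix $\gamma$, and write $X=X_\gamma$, $\ell=\ell_\gamma$, $w=w_\gamma$. There are $mn$ indices $\alpha$, so Lemma 4(1) gives
$$\sum_\alpha|[X,X_\alpha]f|^2\le C|\mathsf Df|^2 .$$
By Lemma 5(2), for every smooth $\varphi$,
$$X\mathsf a(f,\varphi)=\mathsf a(Xf,\varphi)+\mathsf a(f,X\varphi)+\mathcal R,\qquad|\mathcal R|\le C|\mathsf Df||\mathsf D\varphi| .$$
We integrate this identity, using $\int X\mathsf a(f,\varphi)=\int\ell\,\mathsf a(f,\varphi)$ and $\int\mathsf a(f,X\varphi)=-\int L_nf\,X\varphi$. By Lemma 4(3),
$$\Big|\int\mathsf a(Xf,\varphi)\Big|\le C\int\big(|L_nf|+w|\mathsf Df|\big)|\mathsf D\varphi| .$$

Take $\varphi=w^4Xf$. Then $|\mathsf D\varphi-w^4\mathsf DXf|\le4w^3|\mathsf Df|$. Lemma 5(3) and Young's inequality yield
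$$\int w^4|\mathsf DXf|^2\le C\int w^6\big(|L_nf|^2+|\mathsf Df|^2\big).$$
Sum over $\gamma$ and use $Q<3K$:
$$\frac1n\sum_\gamma\int w_\gamma^4|\mathsf DX_\gamma f|^2\le C\mathcal N^2.\tag{19}$$

Let $H_{\alpha\beta}=\nabla^2f(X_\alpha,X_\beta)=X_\beta X_\alpha f-df(\nabla_{X_\beta}X_\alpha)$. Denote by $H_{kl}$ the $m\times m$ blocks of this symmetric matrix. Put $h_k^2=\sum_l|H_{kl}|^2$ and $h^2=\sum_kh_k^2$. By Lemma 4(1),
$$h_k^2\le2\sum_a|\mathsf DX_{k,a}f|^2+C|\mathsf Df|^2 .$$
Therefore
$$\frac1n\sum_k\int w_k^4h_k^2\le C\mathcal N^2.\tag{20}$$

**Step 2: a fourth moment.** Let $|\mathsf D^2f|^2=\sum_\gamma|\mathsf DX_\gamma f|^2$. Integration by parts gives
$$c\int|\mathsf Df|^4\le\int|\mathsf Df|^2\mathsf a(f,f)=-\int f|\mathsf Df|^2L_nf-\int f\,\mathsf a(f,|\mathsf Df|^2).$$
The right side is at most $C\|f\|_\infty\|\mathsf Df\|_4^2\,(\|L_nf\|_2+\|\mathsf D^2f\|_2)$. By (19),
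$$\|\mathsf Df\|_4^2\le C\sqrt n\,\mathcal N^2.\tag{21}$$

**Step 3: splitting $Lf$.** Put $\mathsf D_kf=\sum_a(X_{k,a}f)e_a(x_k)$, so that $\sum_k|\mathsf D_kf|^2\le|\mathsf Df|^2$. By (5), (13) and Lemma 6, $Lf=\Phi_0+\Phi_1+\Phi_2$, where
$$\Phi_0=\sum H_{\alpha\beta}G_{\alpha\beta},\qquad\Phi_1=\sqrt n\sum_k\langle\mathsf D_kf,J_k^0(\mathsf V_{k-1})\rangle,\qquad\Phi_2=\sqrt n\sum_k\langle\mathsf D_kf,r_k\rangle .$$
Since $\mathbb E_nLf=L_nf$, inequality (8) reduces the proposition to
$$\sum_i\mathbb E|\Phi_j-\Phi_j^{(i)}|^2\le C\mathcal N^2\qquad(j=0,1,2).\tag{22}$$
Resampling does not change $x$, so it changes neither $H$ nor $\mathsf Df$.

**Step 4: the term $\Phi_0$.** By Lemma 5(1) and Cauchy–Schwarz,
$$|\Phi_0-\Phi_0^{(i)}|\le\frac{C\lambda_i}n\Big(\sum_l\lambda_l|H_{il}|+\frac1n\sum_{k,l}\lambda_k\lambda_l|H_{kl}|\Big)\le C\lambda_i\Big(\frac{\Lambda^{1/2}h_i}{\sqrt n}+\frac{\Lambda h}n\Big).$$
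By (12),
$$\sum_i\mathbb E_n|\Phi_0-\Phi_0^{(i)}|^2\le C\sum_iw_i^4\Big(\frac{h_i^2}n+\frac{h^2}{n^2}\Big)\le\frac Cn\sum_iw_i^4h_i^2 .$$
Now (20) gives (22) for $j=0$.

**Step 5: the term $\Phi_1$.** The linear part of $J_k^0$ has norm at most $Cw_k/\sqrt n$. By Lemma 5(1),
$$|\Phi_1-\Phi_1^{(i)}|\le\frac{C\lambda_i}n\sum_kw_k|\mathsf D_kf|\le\frac{C\lambda_i}{\sqrt n}|\mathsf Df| .$$
The sum of the squares is at most $C\Lambda|\mathsf Df|^2$, and (12) gives (22) for $j=1$.

**Step 6: the term $\Phi_2$.** Separating the term $k=i$ gives $\sum_i|\Phi_2-\Phi_2^{(i)}|^2\le2Y|\mathsf Df|^2$, where
$$Y=n\max_i|r_i-r_i^{(i)}|^2+n\sum_{i\ne k}|r_k-r_k^{(i)}|^2 .$$
By Lemma 6,
$$\|Y\|_2\le Cn\,(n\cdot n^{-4})^{1/2}+Cn\cdot n^2\cdot n^{-4}\le Cn^{-1/2}.$$
By (21), $\mathbb E[Y|\mathsf Df|^2]\le\|Y\|_2\|\mathsf Df\|_4^2\le C\mathcal N^2$. ∎

## 6. Proof of Theorem 1(a)

The operator $1-L$ is symmetric and bounded below by $1$. It therefore suffices to show that $(1-L)\mathcal C$ is dense in $L^2(\mu)$.

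Cylinder functions with dyadic times are dense. Fix one, $g$, and let $n\to\infty$ through powers of $2$. Constants may now depend on $g$. By ellipticity there is $f_n\in C^\infty(M^n)$ with $(1-L_n)f_n=g$. The maximum principle and the energy identity give
$$\|f_n\|_\infty\le\|g\|_\infty,\qquad\|L_nf_n\|_\infty\le2\|g\|_\infty,\qquad\mathcal E(f_n,f_n)\le\|g\|_2^2 .$$

Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,K]$ and to $0$ on $[2K,\infty)$. Then $\chi_n=\chi(Q)$ lies in $C_c^\infty(\mathcal U)$. On $\mathcal U$, Lemma 4(2) gives
$$|\mathsf DQ|\le\frac6n\sum_kw_k^5\le C .$$
Also, by (16) and Lemmas 4 and 5,
$$|L_nw_k^6|\le C\sum_{i,l}w_i\Big(\delta_{il}+\frac{w_i^2w_l^2}n\Big)\Big(\delta_{lk}+\frac1n\Big)w_k^5\le Cw_k^7 .$$
Since $L_n\chi_n=\chi'(Q)L_nQ+\chi''(Q)\mathsf a(Q,Q)$, the moment bound in (11) yields
$$\|\mathsf D\chi_n\|_\infty+\|L_n\chi_n\|_2\le C .$$

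Let $u_n=\chi_nf_n\in\mathcal C$. We have
$$L_nu_n=\chi_nL_nf_n+f_nL_n\chi_n+2\mathsf a(\chi_n,f_n).$$
Lemma 5 and the bounds above give $\mathcal N(u_n)\le C$. By Proposition 7, the sequence $(1-L)u_n$ is bounded in $L^2(\mu)$.

Let $\varphi$ be a cylinder function with dyadic times. For large $n$ it is a function of $x$, so $\langle f_n,(1-L)\varphi\rangle=\langle g,\varphi\rangle$. By (11), $\|u_n-f_n\|_2\to0$. Hence
$$\langle(1-L)u_n,\varphi\rangle=\langle u_n,(1-L)\varphi\rangle\longrightarrow\langle g,\varphi\rangle .$$
Thus $(1-L)u_n\to g$ weakly. A subspace has the same weak and norm closures, so $g$ lies in the closure of $(1-L)\mathcal C$. ∎

## 7. Pinned paths: proof of Theorem 1(b)

Now $\kappa=0$ and $x_n=o'$, and $M^{n-1}$ replaces $M^n$. Tangent vectors satisfy $v_0=v_n=0$. The density of $x$ is proportional to $\varrho$. Given $x$, the $n$ pieces are the same independent bridges as before, so Lemma 3, (8) and (12) are unchanged.

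The other inputs to Sections 5 and 6 are (5), (11), (13), ellipticity of $L_n$, and Lemmas 4–6. We verify each of them.

**Moment estimates.** On paths up to time $s<1$, the measure $\nu$ has the bounded density $p_{1-s}(\omega_s,o')/p_1(o,o')$ with respect to $\mu$. Its time reversal is the bridge from $o'$ to $o$. Covering $[0,1]$ by $[0,\frac23]$ and $[\frac13,1]$ gives (11), with a larger $K$. It also gives $d(\omega_s,o')=O_*(\sqrt{1-s})$.

Under $\nu$, the process $b$ is a martingale plus $\int\nabla\log p_{1-s}(\omega_s,o')\,ds$. The global estimate
$$|\nabla\log p_t(x,y)|\le C\big(d(x,y)/t+t^{-1/2}\big)$$
of [13, §5.5] shows that this integrand is $O_*((1-s)^{-1/2})$. Since $\int_I(1-s)^{-1/2}ds\le2|I|^{1/2}$, inequality (1) holds under $\nu$. So do (2), (3) and the stability rules in the proof of Lemma 6.

**The operator and Lemma 6.** Formula (4) holds under $\nu$ when $\Psi$ involves times less than $1$ and $v_s=W_sh_s$, with $h$ deterministic, Lipschitz, and zero at both ends. If $h$ vanishes near $1$, this follows from the density above, whose derivative along $v$ is zero for $s$ near $1$. The general case follows by approximation, using (1).

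Repeat the derivation of (5) with $v_s^{t,a}=(s\wedge t-st)W_s\varepsilon_a$. It gives (5) with
$$\Gamma^\circ(t,s)=(t\wedge s-ts)W_tW_s^{-1}$$
and, writing $B_t=\int_0^tW_s^{-1}db_s$,
$$W_t^{-1}Z_t=(1-t)\int_0^ts\,W_s^{-1}\mathrm{Ric}\circ d\omega_s-B_t+tB_1-\frac12\int_0^1(s\wedge t-st)W_s^{-1}\mathrm{Ric}\,db_s .$$
The tensor $\Gamma^\circ$ is positive definite on $M^{n-1}$, so $L_n$ is again elliptic with smooth coefficients.

Taking the differential in $t$ puts $Z$ in the form (6), with $\sigma_s=s(1-s)\mathrm{Ric}-I$. The process $\zeta$ is the sum of a stable Itô correction and of integrals of tame stable processes, evaluated at the current time or at time $1$. So $\zeta$ is stable, and Lemma 6 holds with the same proof.

**The frame and Lemma 4.** For $i\le n$, take
$$(X_{i,a})_k=n^{-1/2}(1_{k\ge i}-k/n)\,\Pi_{k,i}e_a(x_i).$$
Then $\partial_kX_{i,a}=(\delta_{ki}-1/n)\Pi_{k,i}e_a(x_i)$. These vectors are the orthogonal projections of the earlier ones onto $\{v_n=0\}$. So they form a Parseval frame, and (13) holds.

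Their components have length at most $n^{-1/2}$, so (14) and (15) persist. By (15), the extra term in $\partial_kX_{i,a}$ and its derivative along any $X_\alpha$ are at most $C/n$. Each bound in the proof of Lemma 4 allows such a term, so that lemma holds.

**Lemma 5.** Here $\Gamma^\circ(t_k,t_l)=\Gamma(t_k,t_l)-(t_kW_{t_k})(t_lW_{t_l})^*$. Put $T_k=\Pi_k+k\eta_k$. Applying $\partial_k$ to the sequence $(t_jW_{t_j})_j$ gives $n^{-1/2}T_kW_{t_{k-1}}$. Hence
$$G^\circ_{kk}=G_{kk}-\frac1nT_kT_k^*,\qquad G^\circ_{kl}=G_{kl}-\frac1nT_kU_{k-1}\cdots U_{l+1}(U_lT_l^*)\quad(k>l).$$

The map $T_k$ depends only on piece $k$, and $|T_k|\le C\lambda_k$. So the new terms satisfy the bound in Lemma 5(1).

By Lemma 3, (14) and (15), the conditional means of $T_k$ and $U_kT_k^*$, and their derivatives along $X_\gamma$, are at most $Cw_k^2$. For $T_kT_k^*$ the corresponding bound is $Cw_k^4$. Independence now gives Lemma 5(2).

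Finally, the pinned projection replaces $y_k$ by $y_k-W_{t_k}\xi$ for some random $\xi\in T_oM$. The first identity in (18) is unaffected, because
$$\sum_k\langle W_{t_k}\xi,v_k-U_kv_{k-1}\rangle=\langle W_1\xi,v_n\rangle=0 .$$
The second holds for $\Gamma^\circ$ with the new $y_k$. This gives Lemma 5(3).

All the inputs are verified, and Sections 5 and 6 prove Theorem 1(b). ∎

## 8. Proof of Corollary 2

An essentially self-adjoint operator has only one self-adjoint extension. Here it is the Friedrichs extension, which is Markovian. This gives Markov uniqueness.

Let $u$ be as in the corollary. The functional $G\mapsto\langle u,(1-L)G\rangle$ is continuous in the norm of $\mathbb D^{2,1}$. By the Riesz theorem there is $u_0\in\mathbb D^{2,1}$ such that, for all $G\in\mathcal C$,
$$\langle u,(1-L)G\rangle=\langle u_0,G\rangle+\mathcal E(u_0,G)=\langle u_0,(1-L)G\rangle .$$
Since $(1-L)\mathcal C$ is dense, $u=u_0$. The same argument applies to $L^\circ$.

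An element of $W^{2,1}$ lies in the domain of the adjoint of $d^*$ restricted to cylindrical one-forms [10, §2.4]. Testing against the forms $dG$ shows that it satisfies the hypothesis of the corollary with $\kappa=\frac12\mathrm{Ric}$. Hence $W^{2,1}=\mathbb D^{2,1}$. ∎
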